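\documentclass{amsart}
\usepackage{amssymb}
\usepackage{enumitem}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}

\newcommand{\bR}{\mathbb{R}}
\newcommand{\bZ}{\mathbb{Z}}
\newcommand{\Diff}{\operatorname{Diff}}
\newcommand{\Fix}{\operatorname{Fix}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\id}{\mathrm{id}}
\newcommand{\putinbox}[1]{\medskip\noindent\fbox{\parbox{.97\textwidth}{#1}}\medskip}

\title{Ergodicity of minimal analytic group actions on the circle}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that a finitely generated group of real-analytic diffeomorphisms of the circle which acts minimally is ergodic with respect to Lebesgue measure. This is the analytic case of a conjecture of Ghys and Sullivan.

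Earlier results placed algebraic restrictions on the group or dynamical restrictions on the action. Our proof needs neither. It finds small intervals that the group expands to a definite size, by following a cover along a word and refining the cover when it nearly returns to itself.
\end{abstract}

\maketitle

\section{Introduction}
A group of diffeomorphisms of the circle can be irreducible in two senses. It is \emph{minimal} if every orbit is dense, and \emph{ergodic} if every invariant measurable set has zero or full Lebesgue measure. Katok and Herman showed that a single minimal $C^2$ diffeomorphism is ergodic \cite{Herman,KH}. In the 1980s, Ghys and Sullivan conjectured that the same holds for every finitely generated group of $C^2$ diffeomorphisms; see \cite{DKN09,NavasICM} for the history. We prove their conjecture for real-analytic actions.

\begin{theorem}[Minimal actions are ergodic]\label{thm:main}
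Let $G$ be a finitely generated group of real-analytic diffeomorphisms of the circle. If $G$ acts minimally, then it is ergodic with respect to Lebesgue measure.
\end{theorem}

The classical approach is Sullivan's expansion strategy \cite{Sullivan}. One magnifies a neighborhood of a density point of an invariant set, with bounded distortion, until it has a definite size. The strategy breaks down at \emph{non-expandable} points, where every element of $G$ has derivative at most one. Deroin, Kleptsyn and Navas \cite{DKN09} repaired it under a hypothesis $(\star)$, which asks that each non-expandable point be an isolated fixed point, on each side, of some element.

For analytic actions, ergodicity is known when $G$ is not locally discrete, by work of Rebelo and Loray--Rebelo \cite{Rebelo,LR}. For locally discrete groups, $(\star)$ was verified for virtually free groups in \cite{DKN18}, for finitely presented one-ended groups with bounded torsion in \cite{FK}, and for groups with infinitely many ends in \cite{AFK}. To our knowledge the remaining cases, one-ended groups which are not finitely presented or have unbounded torsion, were open. Our argument treats all locally discrete groups at once, and does not use $(\star)$.

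The conjecture was motivated by foliations, and Theorem~\ref{thm:main} has the following translation.

\begin{corollary}\label{cor:foliation}
Let $\mathcal F$ be the suspension foliation of a representation $\pi_1(X)\to\Diff^\omega(S^1)$, where $X$ is a compact connected manifold. If all leaves of $\mathcal F$ are dense, then every measurable union of leaves has zero or full measure.
\end{corollary}

Together with a theorem of \cite{DKN18}, it also gives a dichotomy for arbitrary actions.

\begin{corollary}\label{cor:dichotomy}
Let $G<\Diff^\omega(S^1)$ be finitely generated. Either every minimal set of $G$ has measure zero, or $G$ is minimal and ergodic.
\end{corollary}

One loose inspiration is the way Mann, Manning and Weisman \cite{MMW} adapt Sullivan's coding to boundaries of hyperbolic groups. They give up pointwise expansion, and work instead with a cover by neighborhoods, each of which some group element expands to a definite size. They control words by a pigeonhole argument on the members of the cover, and they confine the ambiguity between different expansions to a finite subset of the group. Our argument has rough analogues of these three ingredients. In \cite{MMW} the expanded neighborhoods come from the fact that every boundary point is conical. Nothing like this is available here, and producing such neighborhoods is the main task.

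To do so, we cover an interval $(x,y)$ by discs which shrink toward $x$ and $y$, and apply a word one letter at a time until some disc is large. The Schwarzian derivative of the word is bounded by a sum of \emph{squares} of derivatives. By an area count, this sum stays small unless some disc nearly returns to an earlier position. A near return produces an element close to the identity, and we then shrink the discs to the scale of its displacement. At the end, the elements used for shrinking let us compare densities in the expanded disc with densities near $x$ and $y$. The picture to keep in mind is that of a finitely generated Fuchsian group of the first kind, whose Cayley graph must cross the geodesic from $x$ to $y$.

Several tools are borrowed. Summing Schwarzian derivatives along orbits is standard in one-dimensional dynamics \cite{dMvS}. Finding elements near the identity by counting, and applying Ghys' commutator argument \cite{Ghys93} to them, is the method of \cite{DKN18,FK,AFK}. Moving density points by near-translations goes back to Katok and Herman.

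\subsection{Necessity of finite generation}
Theorem~\ref{thm:main} fails for countable groups, even for groups of M\"obius transformations.

\begin{example}[A normal subgroup of a surface group]
Let $G$ be the kernel of a surjection from a cocompact Fuchsian surface group onto a nonabelian free group. The limit set of $G$ is the whole circle, so $G$ acts minimally. The surface $\mathbb H^2/G$ is a nonamenable cover of a closed surface, so it carries a nonconstant bounded harmonic function \cite{LS}. The boundary values of this function are measurable, $G$--invariant and nonconstant.
\end{example}

\subsection{Lower regularity}
The conjecture is false for $C^1$ actions \cite{OdR}. We do not settle it for $C^2$ or $C^\infty$ actions, since we rely on the finiteness of fixed point sets and on Ghys' results about analytic maps near the identity. We also do not prove $(\star)$ itself.

\subsection*{Outline}
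Section~\ref{sec:setup} reduces the theorem to locally discrete groups and collects facts about them. In Section~\ref{sec:scale} we describe our covers and show how to refine them. Section~\ref{sec:expand} produces expanded neighborhoods, and Section~\ref{sec:proof} uses these to prove Theorem~\ref{thm:main} and its corollaries.

\section{Set-up: locally discrete groups}\label{sec:setup}
We write $S^1=\bR/\bZ$, and use \cite{NavasBook} as a general reference. Let $G$ be as in Theorem~\ref{thm:main}. Since $S^1$ is connected, the orientation-preserving subgroup of $G$ is still minimal, so we assume that $G$ preserves orientation.

If $G$ preserves a probability measure, then it is topologically conjugate to a group of rotations. Being finitely generated and minimal, it contains an element with irrational rotation number, and the theorem of Katok and Herman applies. If $G$ preserves no probability measure, then some element has a hyperbolic fixed point, by Sacksteder's theorem in the form given in \cite{DKN07}. By minimality, such points are dense.

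The group $G$ is \emph{locally discrete} if no sequence of nontrivial elements converges to the identity in the $C^1$ topology on an interval. Suppose there is such a sequence, on an interval containing a hyperbolic fixed point. Then, in a suitable local $C^1$ coordinate, every small translation is a $C^1$ limit of elements of $G$ (see \cite{Rebelo,LR}, and \cite{DKN18} for this formulation). An invariant measurable set is then locally invariant under translations, up to null sets. So it is null or conull in some interval, and by minimality in the whole circle.

\putinbox{From now on $G<\Diff^\omega_+(S^1)$ is finitely generated, minimal and locally discrete, and preserves no probability measure. We let $\Gamma$ be the group of all lifts to $\bR$ of elements of $G$.}

We use the following two known results. The first is due to Hector; see \cite{Ghys87}, and \cite{AFK} for the locally discrete case.

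\begin{lemma}[Hector]\label{lem:hector}
The stabilizer of a point, in $G$ or in $\Gamma$, is trivial or infinite cyclic.
\end{lemma}

For a finite set $\Sigma_0$ of diffeomorphisms, let $\Sigma_{k+1}$ consist of the commutators $[a^{\pm1},b^{\pm1}]$ with $a\in\Sigma_k$ and $b\in\Sigma_k\cup\Sigma_{k-1}$, where $\Sigma_{-1}=\emptyset$.

\begin{theorem}[Ghys \cite{Ghys93}]\label{thm:ghys}\leavevmode
\begin{enumerate}
\item There is a universal $\epsilon_0>0$ with the following property. If the elements of $\Sigma_0$ are holomorphic and $\epsilon_0$--close to the identity on the unit disc, then the elements of $\Sigma_k$ are defined on the disc of radius $1/2$, and converge uniformly to the identity there.
\item If $\Sigma_0\subset\Diff^\omega_+(S^1)$ and $\Sigma_k=\{\id\}$ for all large $k$, then $\Sigma_0$ generates a solvable group.
\end{enumerate}
\end{theorem}

\subsection{Distortion}
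We write $d_g(u)=g(u)-u$, and $D(u,r)$ for the complex disc of radius $r$ about a real point $u$. The nonlinearity and Schwarzian derivative of $g$ are
\[ Ng=g''/g',\qquad Sg=(Ng)'-\tfrac12(Ng)^2. \]
They satisfy $N(f\circ g)=(Nf\circ g)g'+Ng$ and $S(f\circ g)=(Sf\circ g)(g')^2+Sg$.

\begin{lemma}\label{lem:riccati}\leavevmode
\begin{enumerate}
\item If $g\in\Gamma$ and $|Sg|\le 1/(100r^2)$ on $[u-r,u+r]$, then $|Ng(u)|\le 3/r$.
\item Let $g$ be holomorphic on $D(u,r)$ with nonvanishing derivative, and let $a\le 1/100$. If $|Ng(u)|\le a/r$ and $|Sg|\le a/r^2$, then $|Ng|\le 3a/r$ on $D(u,r)$.
\end{enumerate}
\end{lemma}
\begin{proof}
We have $(Ng)'=Sg+\frac12(Ng)^2$. Wherever $|Ng|\ge 3/r$, the hypothesis of (1) gives $(Ng)'\ge 0.49(Ng)^2$. So if $|Ng(u)|>3/r$, then $Ng$ blows up within distance $r$ of $u$, which is impossible. For (2), integrate along a radius. As long as $|Ng|\le 3a/r$ we get $|Ng|\le(2a+\frac92a^2)/r<3a/r$.
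\end{proof}

\subsection{Elements near the identity}
\begin{definition}
Let $0<r\le1$. An element $f\in\Gamma$ is \emph{$\lambda$--small on $D(u,r)$} if it extends holomorphically to this disc, with $|f'-1|\le\lambda$ on the disc and $|d_f(u)|\le\lambda r$.
\end{definition}

\begin{lemma}\label{lem:conj}
Suppose $g\in\Gamma$ is holomorphic on $D(u,r)$, with $|Ng|\le1/(100r)$ and $g'(u)r\le 4$. If $f$ is $\lambda$--small on $D(u,r/2)$ and $\lambda\le1/100$, then $gfg^{-1}$ is $3\lambda$--small on $D(g(u),g'(u)r/4)$.
\end{lemma}
\begin{proof}
The derivative of $g$ stays within $2\%$ of $g'(u)$. So $g$ is injective, and $g(D(u,0.3r))$ contains the stated disc. For $z\in D(u,0.3r)$ we have $|f(z)-z|\le\lambda r$. Hence $(gfg^{-1})'(gz)=f'(z)g'(fz)/g'(z)$ is within $2\lambda$ of $1$. The displacement at $g(u)$ is at most $0.51\lambda g'(u)r$.
\end{proof}

The next lemma supplies the finite set which will control different expansions of the same neighborhood.

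\begin{lemma}\label{lem:finite}
For each $r>0$, only finitely many elements of $\Gamma$ are $\frac12$--small on some disc of radius at least $r$.
\end{lemma}
\begin{proof}
Elements of $\Gamma$ commute with integer translations, so we may take the centers in $[0,1]$. An infinite sequence $f_n$ of distinct such elements would have a subsequence converging on a fixed disc to an injective map. Along it, $f_{n+1}^{-1}f_n\to\id$ on an interval, contrary to local discreteness.
\end{proof}

\begin{lemma}[Margulis lemma]\label{lem:margulis}
There is a universal $\lambda_0>0$ with the following property. Let $f,h\in\Gamma$ be nontrivial and $\lambda_0$--small on a common disc.
\begin{enumerate}
\item The group $\langle f,h\rangle$ preserves a nonzero Radon measure on $\bR$.
\item If $f$ has a fixed point, then $h$ preserves $\Fix(f)$. If $h$ also has a fixed point, then $\Fix(h)=\Fix(f)$.
\end{enumerate}
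\end{lemma}
\begin{proof}
Let $H$ be the image of $\langle f,h\rangle$ in $G$. Rescale the disc and apply Theorem~\ref{thm:ghys}. By local discreteness the sets $\Sigma_k$ are eventually trivial, so $H$ is solvable. It therefore preserves a probability measure, which lifts to give (1).

If $f$ has a fixed point, this measure is supported on the finite fixed set of $f$ in $S^1$. So $H$ has a finite orbit, and is virtually cyclic by Lemma~\ref{lem:hector}. Thus all elements of infinite order in $H$ have the same periodic points. For an element of $\Gamma$ with a fixed point, the fixed set is the preimage of the periodic set in $S^1$. Comparing $f$ with $hfh^{-1}$ and with $h$ gives (2).
\end{proof}

\begin{lemma}\label{lem:anchor}
There are $\lambda_1>0$ and a dense set of points $u\in\bR$ with the following properties.
\begin{enumerate}
\item Some $\gamma\in\Gamma$ has $\gamma(u)=u$ and $\gamma'(u)>1$.
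\item There is $r_u>0$ such that no nontrivial element of $\Gamma$ is $\lambda_1$--small on $D(u,r)$, for any $r\le r_u$.
\end{enumerate}
\end{lemma}
\begin{proof}
Choose $\gamma$ and $p$ with $\gamma(p)=p$ and $\mu=\gamma'(p)>1$. By Koenigs' linearization, there is $r_*\in(0,1)$ such that $\gamma^k$ is holomorphic on $D(p,r)$, with $|N\gamma^k|\le1/(100r)$, whenever $k\ge0$ and $\mu^kr\le r_*$. By Lemma~\ref{lem:conj}, an element which is $\lambda$--small on a tiny disc about $p$ has a conjugate which is $3\lambda$--small on a disc about $p$ of radius at least $r_*/(4\mu)$. For nontrivial elements, local discreteness then bounds $\lambda$ from below. A further application of Lemma~\ref{lem:conj} carries this bound to every point in the orbit of $p$, at the cost of a factor $3$.
\end{proof}

\subsection{Densities}
Let $A\subset\bR$ be a $\Gamma$--invariant measurable set which is neither null nor conull. We aim for a contradiction. For an interval $J$, put
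\[ \theta(J)=|J\setminus A|/|J|. \]
We write $[a,b]$ for the closed interval with endpoints $a$ and $b$, in either order.

\begin{lemma}\label{lem:density}\leavevmode
\begin{enumerate}
\item For each $r>0$, the values $\theta(J)$ with $|J|\ge r$ have a positive lower bound.
\item Let $p\in\Gamma$ be nontrivial and have a fixed point. The values $\theta([w,f(w)])$, where $\Fix(f)=\Fix(p)$ and $w\notin\Fix(p)$, have a positive lower bound.
\end{enumerate}
\end{lemma}
\begin{proof}
By minimality, the complement of $A$ has positive measure in every interval. Since $A$ is periodic, (1) follows.

For (2), let $q$ generate the stabilizer of a point of $\Fix(p)$. Then $\Fix(q)=\Fix(p)$, and each $f$ is a nonzero power of $q$. So it suffices to treat the intervals $[w,q(w)]$. The iterates of such an interval have disjoint interiors and total length at most $1$. By Denjoy's estimate, all powers of $q$ therefore have uniformly bounded distortion on it. The set $\bR\setminus\Fix(q)$ has finitely many components modulo $\bZ$, so some iterate has length bounded below in terms of $q$. Now apply (1).
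\end{proof}

We will also use an elementary covering fact. If a bounded measurable set is covered, up to a null set, by nondegenerate closed intervals, then finitely many of them, with no point lying in more than two, cover all but an arbitrarily small part of it.

\section{Properties of scale functions}\label{sec:scale}
Throughout this section $I=(x,y)$ is an interval of length at most $1$. Put
\[ C=10^6,\qquad \kappa=C^{-3},\qquad M=\frac1{8C\kappa},\qquad \rho_0(u)=\frac{\kappa}{1000}\dist(u,\{x,y\}). \]
A further absolute constant $\Lambda\ge2$ is specified after Lemma~\ref{lem:propagate}; no argument up to that point uses its value.

\putinbox{We fix $\delta>0$, small in terms of all absolute constants, with $\Lambda\delta\le\min(\lambda_0,\lambda_1)$. It does not depend on $I$. The constants implicit in $O(\cdot)$ are absolute.}

Our covers consist of the discs $D(u,\rho(u))$, for functions $\rho$ of the following kind.

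\begin{definition}[Scale functions]\label{def:scale}
A \emph{scale function} is a function $0\le\rho\le\rho_0$ on $I$, together with a partition of $I$ into finitely many intervals, called \emph{top} and \emph{lowered pieces}, such that the following hold.
\begin{enumerate}[label=(S\arabic*)]
\item\label{S:top} On a top piece, $\rho=\rho_0$.
\item\label{S:low} For each lowered piece $U$ there is a nontrivial $f\in\Gamma$ with
\[ \rho=|d_f|/\delta\quad\text{and}\quad|f'-1|\le\kappa\delta\quad\text{on }U. \]
Moreover $\rho>0$ on the interior of $U$, we have $\sup_U\rho\le2\kappa|U|$, and $f$ is $\Lambda\delta$--small on $D(u,\rho(u)/2)$ for each $u\in U$ with $\rho(u)>0$.
\item\label{S:jump} At a common endpoint of two pieces, each one-sided value of $\rho$ is at most $C$ times the other. The two values agree if one of the pieces is a top piece.
\end{enumerate}
\end{definition}

We regard pieces as closed in $I$, so that $\rho$ has two values at a common endpoint. A statement about all points of $I$ refers to both values, and a statement about a subinterval refers to the inner values at its ends. Note that $\rho$ is $\kappa$--Lipschitz on each piece, and that $\rho_0$ is itself a scale function.

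\begin{lemma}\label{lem:slow}
If $\rho(u)>0$ and $|v-u|\le M\rho(u)$, then $v\in I$ and
\[ \rho(u)/(4C)\le\rho(v)\le4C\rho(u). \]
\end{lemma}
\begin{proof}
The first claim follows from $\rho\le\rho_0$. Move from $u$ toward $v$. Apart from jumps, $\rho$ changes by at most $\kappa M\rho(u)=\rho(u)/(8C)$. At the first jump we enter a lowered piece, with a value between $\rho(u)/(2C)$ and $2C\rho(u)$. By \ref{S:low} this piece has length at least $2M\rho(u)$, so there is no second jump.
\end{proof}

\begin{definition}
An element $g\in\Gamma$ is \emph{adapted} to $\rho$ if, whenever $\rho(u)>0$, it extends holomorphically to $D(u,\rho(u))$ with nonvanishing derivative and with $|Sg|\le\delta^2/\rho(u)^2$. A \emph{ratio} is an element $h=g_2^{-1}g_1$, where $g_1$ and $g_2$ are adapted.
\end{definition}

An element adapted to $\rho$ is adapted to any smaller scale function. Although the definition only bounds the Schwarzian derivative, the overlap between discs turns this into a bound on distortion.

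\begin{lemma}\label{lem:affine}
If $g$ is adapted and $\rho(u)>0$, then $|Ng|\le1/(100\rho(u))$ on $D(u,\rho(u))$.
\end{lemma}
\begin{proof}
By Lemma~\ref{lem:slow}, $|Sg|\le16C^2\delta^2/\rho(u)^2$ on the real interval of radius $M\rho(u)$ about $u$. Part (1) of Lemma~\ref{lem:riccati} gives $|Ng(u)|\le3/(M\rho(u))$, and part (2) finishes the proof.
\end{proof}

\subsection{Ratios near the identity}
Where $\rho(v)>0$, put
\[ \|h\|_v=|d_h(v)|/\rho(v)+|d_h'(v)|+\rho(v)|d_h''(v)|. \]
We first show that the displacement of a ratio near the identity is almost quadratic.

\begin{lemma}\label{lem:taylor}
Fix $K\ge1$, and suppose $\delta$ is small in terms of $K$. Let $h$ be a ratio with $\|h\|_v\le K\delta$, and write $r=\rho(v)$.
\begin{enumerate}
\item Let $T\ni v$ be an interval of length at most $Kr$ on which $\rho\ge r/K$. Let $p$ be the Taylor polynomial of degree two of $d_h$ at $v$, and let $E=d_h-p$. Then $|E|/r+|E'|+r|E''|\le\delta^{3/2}$ on $T$.
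\item The element $h$ is $5K\delta$--small on $D(v,r/2)$.
\end{enumerate}
\end{lemma}
\begin{proof}
Rescale so that $r=1$. Since $g_1=g_2h$, we have
\begin{equation}\label{eq:ratio}
Sh=Sg_1-(Sg_2\circ h)(h')^2.
\end{equation}
Let $T'\subset T$ be the largest interval containing $v$ on which $|d_h|$, $|d_h'|$ and $|d_h''|$ are at most $\delta^{0.9}$. For $t\in T'$ we have $h(t)\in D(t,\rho(t))$, so $|Sh(t)|\le3K^2\delta^2$. Now $d_h'''=h'Sh+\frac32(d_h'')^2/h'$. So on $T'$, the function $E$ and its first two derivatives are bounded by $\delta^{1.8}$ times a constant depending on $K$. The polynomial $p$ and its derivatives are bounded by $\delta$ times such a constant. Hence $T'=T$, and (1) follows.

By Lemma~\ref{lem:affine}, each $g_i'$ stays within $2\%$ of $g_i'(v)$ on $D(v,1)$. Also $g_1(v)=g_2(h(v))$ and $g_1'(v)=g_2'(h(v))h'(v)$. So $g_2$ is injective on $D(v,1)$, and its image contains $g_1(D(v,1/2))$. Thus $h$ is holomorphic on $D(v,1/2)$, where \eqref{eq:ratio} gives $|Sh|\le3\delta^2$. By Lemma~\ref{lem:riccati}, $|Nh|\le6K\delta$ on this disc, and (2) follows.
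\end{proof}

We only apply this lemma with absolute constants $K$. We combine it with Markov's inequalities, which say that a quadratic polynomial $p$ on an interval of length $w$ satisfies
\begin{equation}\label{eq:markov}
w|p'|\le8\sup|p|,\qquad w^2|p''|\le16\sup|p|.
\end{equation}

\putinbox{For the rest of this section, $h$ is a nontrivial ratio and $u_0$ is a point with $\rho(u_0)>0$ and $\|h\|_{u_0}\le\delta^{3/2}$. An interval $Y\subset I$ is \emph{admissible} if it contains $u_0$, and if $\rho>0$ and $|d_h|\le3\delta\rho$ on its interior.}

\begin{lemma}\label{lem:propagate}
There is an absolute constant $\Lambda_1\ge1$ with the following property. If $Y$ is admissible, then $\|h\|_v\le\Lambda_1\delta$ for every $v\in Y$ and every positive value of $\rho(v)$.
\end{lemma}
\begin{proof}
Suppose the bound holds at $v\in Y$, and let $T=[v-\rho(v),v+\rho(v)]$. By Lemma~\ref{lem:slow} we may apply Lemma~\ref{lem:taylor} on $T$; let $p$ be the resulting polynomial. If $u_0\in T$, then $|p|=O(\delta^{3/2})\rho(v)$ on $T$. Otherwise, the half of $T$ facing $u_0$ lies in $Y$, and there $|p|\le(12C+1)\delta\rho(v)$.

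In either case \eqref{eq:markov} gives $\|h\|_t=O(\delta)$ for all $t\in T$, with a constant that does not depend on $\Lambda_1$. Take $\Lambda_1$ to be this constant. The bound then spreads from $u_0$ along $Y$.
\end{proof}

We put $\Lambda=5\Lambda_1$. By Lemma~\ref{lem:taylor}, $h$ is $\Lambda\delta$--small on $D(v,\rho(v)/2)$ at the points $v$ of Lemma~\ref{lem:propagate}.

The next lemma is where discreteness enters the construction. It says that if $h$ moves one point of a lowered piece much less than $f$ does, then the same is true on the whole piece.

\begin{lemma}[No crossing]\label{lem:crossing}
Let $U$ be a lowered piece with element $f$, and let $Y$ be admissible. Suppose that $0<|d_f(e)|$ and $|d_h(e)|\le|d_f(e)|/C$ for some $e\in U\cap Y$. Then $Y\cup U$ is admissible, and for all $v\in U$ with $\rho(v)>0$ we have
\begin{equation}\label{eq:crossing}
|d_h(v)|\le\frac5C|d_f(v)|,\qquad |d_h'(v)|+\frac{\rho(v)}{4\kappa}|d_h''(v)|\le\frac{700}C\kappa\delta.
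\end{equation}
\end{lemma}
\begin{proof}
Both $f$ and $h$ are $\Lambda\delta$--small on $D(e,\rho(e)/2)$, so Lemma~\ref{lem:margulis} applies. Let $V$ be the component of $\bR\setminus\Fix(f)$ containing $e$. We claim that $f$ and $h$ preserve $V$ and a nonzero Radon measure $\mu$ on $V$. If $V=\bR$, this is part (1) of that lemma. Otherwise $h$ preserves $\Fix(f)$, and $h(e)\in V$ because $|d_h(e)|\le|d_f(e)|/C$. So $h$ fixes the endpoints of $V$. By Lemma~\ref{lem:hector}, $f$ and $h$ are powers of one element, and we take the counting measure on one of its orbits in $V$.

For $k\in\langle f,h\rangle$, let $\tau(k)$ be the signed measure of the half-open interval from $v$ to $k(v)$. This is independent of $v\in V$, and is a homomorphism. We have $\tau(f)\ne0$, since $f$ has no fixed point in $V$.

Put $n=C/2$. Successive steps of an $h$--orbit or an $f$--orbit near $e$ have lengths in ratio $1+O(\delta)$. So $h^n(e)$ lies between $f^{-1}(e)$ and $f(e)$, and $n|\tau(h)|\le|\tau(f)|$. It follows that for every $v\in V$ the point $h^n(v)$ lies between $f^{-2}(v)$ and $f^2(v)$. So does $h(v)$. Thus $|d_h|\le3|d_f|=3\delta\rho$ on $U$, and $Y\cup U$ is admissible. By Lemma~\ref{lem:propagate}, successive steps of $h$ near any $v\in U$ also have lengths in ratio $1+O(\delta)$. Hence $n|d_h(v)|\le2(1+O(\delta))|d_f(v)|$, which gives the first inequality.

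For the second, let $w=\rho(v)/(4\kappa)$. By \ref{S:low}, $U$ contains an interval of length $w$ with endpoint $v$. On it, $\rho$ lies between $\frac34\rho(v)$ and $\frac54\rho(v)$. By Lemma~\ref{lem:taylor} and the first inequality, the Taylor polynomial of $d_h$ at $v$ is bounded by $7\delta\rho(v)/C$ on this interval. Now apply \eqref{eq:markov}.
\end{proof}

\subsection{Refinement}
We can now shrink a cover to the scale of the displacement of $h$.

\begin{proposition}[Refinement]\label{prop:refine}
There is an admissible interval $Y$, closed in $I$, such that the function $\rho'$ equal to $|d_h|/\delta$ on $Y$ and to $\rho$ elsewhere is a scale function. Moreover:
\begin{enumerate}
\item $\rho'\le\rho$;
\item $Y$ contains $W=[u_0-M\rho(u_0),u_0+M\rho(u_0)]$, and $\rho'\le\rho/2$ on $W$;
\item $h$ is $\Lambda\delta$--small on $D(v,\rho(v)/2)$, for each $v\in Y$ with $\rho(v)>0$.
\end{enumerate}
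\end{proposition}

We call $\rho'$ the \emph{refinement of $\rho$ by $h$ along $Y$}.

\begin{proof}
We grow $Y$ from $u_0$ in both directions, one piece at a time, by the following rules.
\begin{itemize}
\item In a top piece, stop at the first point where $|d_h|=\delta\rho_0$, if there is one.
\item On reaching a lowered piece with element $f$ at a point $e$, include the whole piece if $|d_h(e)|\le|d_f(e)|/C$, and stop otherwise.
\item Stop at any zero of $\rho$.
\end{itemize}
By Lemmas~\ref{lem:slow} and~\ref{lem:taylor}, $|d_h|=O(\delta^{3/2})\rho$ on $W$. So we do not stop inside $W$, and (2) holds. By Lemma~\ref{lem:crossing}, $Y$ is admissible at every stage, and (1) holds. Lemma~\ref{lem:propagate} gives (3).

The main point is that
\begin{equation}\label{eq:slope}
|h'-1|\le\kappa\delta\quad\text{on }Y.
\end{equation}
On lowered pieces this follows from \eqref{eq:crossing}. Let $v\in Y$ lie in a top piece, and let $e$ be the point where we entered that piece. (We merge adjacent top pieces.) Either $e=u_0$, or $e$ is the endpoint of an included lowered piece, where $\rho$ is continuous by \ref{S:jump}. In both cases the second inequality of \eqref{eq:crossing} holds at $e$, with $\rho(e)=\rho_0(e)$.

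Suppose first that $|v-e|\le25\rho_0(e)/\kappa$. Lemma~\ref{lem:taylor}, applied at $e$, gives
\[ |d_h'(v)|\le100\cdot\frac{700}C\kappa\delta+\delta^{3/2}<\kappa\delta. \]
Otherwise, $[e,v]$ contains an interval of length $20\rho_0(v)/\kappa$ ending at $v$. On it, the Taylor polynomial of $d_h$ at $v$ is bounded by $1.1\,\delta\rho_0(v)$. By \eqref{eq:markov}, $|d_h'(v)|\le8.8\,\kappa\delta/20$. This proves \eqref{eq:slope}.

Cut $Y$ at the finitely many fixed points of $h$, and declare the resulting intervals to be lowered pieces with element $h$. We check \ref{S:low} for such a piece $U$. The smallness of $h$ follows from (1) and (3). By \eqref{eq:slope}, $\rho'$ is $\kappa$--Lipschitz on $U$. If $\rho'$ tends to zero at an end of $U$, this gives $\sup_U\rho'\le\kappa|U|$. Otherwise $U=Y\supset W$. Then $\rho'(u_0)\le\delta^{1/2}\rho(u_0)\le\kappa|U|$, so $\sup_U\rho'\le2\kappa|U|$.

It remains to check \ref{S:jump} at an endpoint $e\in I$ of $Y$. If we stopped by the first rule, then $\rho'$ is continuous at $e$. If we stopped at a zero of $\rho$, then both values of $\rho'$ vanish by (1). Otherwise we stopped at a lowered piece whose element $f$ satisfies $|d_h(e)|>|d_f(e)|/C$. If we arrived from a top piece, then $|d_h(e)|\le\delta\rho_0(e)=|d_f(e)|$. If we arrived from a lowered piece, then \eqref{eq:crossing} and \ref{S:jump} for $\rho$ give $|d_h(e)|\le5|d_f(e)|$. So \ref{S:jump} holds in all cases.
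\end{proof}

\section{Expanded neighborhoods}\label{sec:expand}
Choose lifts of a finite symmetric generating set of $G$. There are $a>0$ and $C_0\ge1$ such that each of these lifts $s$ is holomorphic on the strip $|\operatorname{Im}z|<a$, with $0<|s'|\le C_0$ and $|Ss|\le C_0$ there. This is the only use of finite generation in the locally discrete case.

\putinbox{For the rest of the paper we fix $\epsilon=\min\{a/2,\ \delta^8/(16C_0)\}$.}

The following proposition resembles the expanded neighborhoods lemma of \cite{MMW}. It is essential that $\epsilon$ does not depend on $I$.

\begin{proposition}[Expanded neighborhoods]\label{prop:expand}
Let $I$ be an interval of length at most $1$. There are a scale function $\rho$ obtained from $\rho_0$ by finitely many refinements, an element $g$ adapted to $\rho$, and a point $u^*\in I$, such that
\[ \epsilon<g'(u^*)\rho(u^*)\le1. \]
We may take $u^*$ not to be an endpoint of a piece at any stage.
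\end{proposition}

We first show that a large sum of derivatives forces a near return.

\begin{lemma}[Near returns]\label{lem:return}
Let $g_0,\dots,g_n$ be adapted to $\rho$, with distinct images in $G$. Suppose that at some point $u$ the numbers $t_i=g_i'(u)\rho(u)$ satisfy $t_i\le\epsilon$ and $\sum t_i^2>\delta^2/(4C_0)$. Then there is a nontrivial ratio $h$ with $\|h\|_u\le\delta^{3/2}$.
\end{lemma}
\begin{proof}
Write $r=\rho(u)$ and $\epsilon_k=\epsilon\exp(-k\delta^2)$. We record three pieces of data about an index $i$. The first is the $k\ge0$ with $\epsilon_{k+1}<t_i\le\epsilon_k$. The second is the position of $g_i(u)$ modulo $1$, in a partition of the circle into at most $2/(\delta^2\epsilon_k)$ arcs of length at most $\delta^2\epsilon_k$. The third is the position of $rNg_i(u)$, in a partition of $[-\frac1{100},\frac1{100}]$ into at most $1/\delta^2$ intervals of length at most $\delta^2$. If no two indices had the same data, then
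\[ \sum_it_i^2\le\sum_{k\ge0}\frac{2\epsilon_k}{\delta^4}\le\frac{4\epsilon}{\delta^6}\le\frac{\delta^2}{4C_0}. \]
So two indices $i\ne j$ have the same data. Choose $m\in\bZ$ with $|g_i(u)+m-g_j(u)|\le2\delta^2t_j$, and let $h=g_j^{-1}\circ(g_i+m)$. This is a nontrivial ratio.

By Lemma~\ref{lem:affine}, $|d_h(u)|=O(\delta^2)r$, and therefore $h'(u)=g_i'(u)/g_j'(h(u))=1+O(\delta^2)$. Since $(Ng_j)'=O(1/r^2)$ near $u$, we also have
\[ Nh(u)=Ng_i(u)-Ng_j(h(u))h'(u)=O(\delta^2)/r. \]
Thus $\|h\|_u=O(\delta^2)$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:expand}]
Choose $u_1\in I$ as in Lemma~\ref{lem:anchor}, and put $b=\min\{\rho_0(u_1),2r_{u_1}\}$. We claim that $\rho(u_1)\ge b$ after any sequence of refinements. Indeed, suppose a refinement by $h$ first brings the value from $\rho(u_1)\ge b$ down to $\rho'(u_1)<b$. Then $|d_h(u_1)|<\delta b$. So by Proposition~\ref{prop:refine}(3), $h$ is $\Lambda\delta$--small on $D(u_1,b/2)$, contrary to Lemma~\ref{lem:anchor}.

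Choose an element of $G$ whose derivative at $u_1$ exceeds $\epsilon/b$, and write it as a shortest word in the generators. Let $g_0=\id$ and $g_{i+1}=s_{i+1}g_i$ be the lifted partial products. They have distinct images in $G$.

Suppose that $g_0,\dots,g_n$ are adapted to the current scale function $\rho$, and that $g_i'\rho\le\epsilon$ on $I$ for $i<n$. This holds for $n=0$ and $\rho=\rho_0$. If $g_n'\rho>\epsilon$ somewhere, we stop and take $g=g_n$. The inequality then holds on an interval, from which we choose $u^*$. The upper bound is clear if $n=0$, and follows from $g_n'\le C_0g_{n-1}'$ otherwise.

If we do not stop, we refine $\rho$ until
\begin{equation}\label{eq:cost}
\rho(u)^2\sum_{i=0}^ng_i'(u)^2\le\frac{\delta^2}{4C_0}\qquad\text{for all }u\in I.
\end{equation}
Whenever \eqref{eq:cost} fails at a point $u_0$, Lemma~\ref{lem:return} and Proposition~\ref{prop:refine} provide a refinement. This preserves our hypotheses, since $\rho$ only decreases.

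Only finitely many such refinements are needed. For there is $r>0$, depending only on $g_0,\dots,g_n$, such that $\rho(u_0)\ge r$ wherever \eqref{eq:cost} fails. The refinement at least halves $\rho$ on $[u_0-r,u_0+r]$, where $\rho\ge r/(4C)$. So it decreases the finite, nonnegative quantity $\int_I\log^+(8C\rho/r)$ by at least $2r\log2$.

Once \eqref{eq:cost} holds, $g_{n+1}$ is adapted. Indeed, for $i\le n$, Lemma~\ref{lem:affine} gives $|g_i'|\le2g_i'(u)$ on $D(u,\rho(u))$. So $g_i$ maps this disc into the strip $|\operatorname{Im}z|<2\epsilon\le a$. Hence $g_{n+1}$ is holomorphic on the disc, with nonvanishing derivative, and
\[ |Sg_{n+1}|=\Bigl|\sum_{i=0}^n(Ss_{i+1}\circ g_i)(g_i')^2\Bigr|\le4C_0\sum_{i=0}^ng_i'(u)^2\le\frac{\delta^2}{\rho(u)^2}. \]
We can therefore continue. Since $\rho(u_1)\ge b$ throughout, we stop at the end of the word at the latest.
\end{proof}

\section{Proofs of Theorem~\ref{thm:main} and its corollaries}\label{sec:proof}
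Recall that $A$ is an invariant set which is neither null nor conull, and that $\theta$ is the density of its complement. We will find one interval on which $\theta$ is both very small and bounded below.

Let $c_1>0$ be the bound from Lemma~\ref{lem:density}(1) for $r=\epsilon/10$. Let $F$ be the set of nontrivial elements of $\Gamma$ that have a fixed point and are $\frac12$--small on some disc of radius at least $\epsilon/4$. By Lemma~\ref{lem:finite}, $F$ is finite. Let $c_2>0$ be a common bound in Lemma~\ref{lem:density}(2) for all $p\in F$. Fix $\eta>0$ with
\begin{equation}\label{eq:eta}
18\eta<\min\{c_1/2,\ c_2/16\}.
\end{equation}

By the Lebesgue density theorem, there are $\ell\in(0,1)$ and a set $B$ of positive measure such that $\theta(J)\le\eta$ for every interval $J$ of length at most $\ell$ which meets $B$. Applying the density theorem to $B$, we find points $x<y$ with $y-x\le\ell$ and the following property. In every interval of length at most $y-x$ which contains $x$ or $y$, the density of $B$ exceeds $1-10^{-4}\kappa$. It follows that
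\begin{equation}\label{eq:meetsB}
[u-\rho_0(u)/10,\ u+\rho_0(u)/10]\cap B\ne\emptyset\qquad\text{for all }u\in I=(x,y).
\end{equation}

\putinbox{From here on we fix $\rho$, $g$ and $u^*$ as given by Proposition~\ref{prop:expand} for this interval $I$.}

Consider those refinements whose interval $Y$ contains $u^*$. Let $h_1,\dots,h_k$ be their elements, in order; possibly $k=0$. Let
\[ \rho_0(u^*)=r_0\ge r_1\ge\dots\ge r_k=\rho(u^*)>0 \]
be the successive values of the scale function at $u^*$. Thus $|d_{h_j}(u^*)|=\delta r_j$, and $h_j$ is $\Lambda\delta$--small on $D(u^*,r_{j-1}/2)$. Put $J_j=[u^*-r_j/10,u^*+r_j/10]$.

We first show that $\theta$ stays small as long as the elements $h_j$ have no fixed points. The bound does not deteriorate with $j$.

\begin{lemma}\label{lem:spread}
If none of $h_1,\dots,h_j$ has a fixed point, then $\theta(J_j)\le18\eta$.
\end{lemma}
\begin{proof}
Call a closed interval $T$ \emph{marked} if there is $\phi\in\Gamma$ such that $|N\phi|\le1/|T|$ on $T$, and $\phi(T)$ meets $B$ and has length at most $\ell$. A marked interval has $\theta(T)\le3\eta$. We claim that each point of $J_j$ lies in a marked interval of length at most $|J_j|$. These intervals lie in an interval of length $3|J_j|$, so the lemma then follows from the covering fact of Section~\ref{sec:setup}.

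The interval $J_0$ is marked, by \eqref{eq:meetsB}. Assume the claim for $j$, and suppose that $h=h_{j+1}$ has no fixed point. Let $v\in J_{j+1}$. Choose a marked interval $T\ni v$ with $|T|\le|J_j|$, with element $\phi$, and a point $z\in T\cap\phi^{-1}(B)$. We may assume that $|T|>|J_{j+1}|$, since otherwise we are done.

The interval $T$ lies within $0.3r_j$ of $u^*$. Within $0.4r_j$ of $u^*$ we have $|h'-1|\le\Lambda\delta$, and Cauchy's estimate gives $Nh^{\pm1}=O(\delta)/r_j$. Hence $|d_h(v)|=O(\delta)|J_{j+1}|$, and $|d_h|=O(\delta)|T|$ on $T$. In particular, $T$ contains one of the intervals $[z,h(z)]$ and $[z,h^{-1}(z)]$; call it $Q$. Since $h$ has no fixed point, some iterate $T'=h^n(Q)$ contains $v$. Its length is $O(\delta)|J_{j+1}|$.

The iterates of $Q$ between $Q$ and $T'$ have disjoint interiors, and lie within $0.4r_j$ of $u^*$. So the intermediate powers of $h$ have distortion $1+O(\delta)$ on $T'$, and the chain rule gives $Nh^{-n}=O(\delta)/|T'|$ on $T'$. Therefore
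\[ |N(\phi h^{-n})|\le\frac1{|T|}\cdot\frac{2|Q|}{|T'|}+\frac{O(\delta)}{|T'|}=\frac{O(\delta)}{|T'|}\qquad\text{on }T'. \]
The interval $\phi h^{-n}(T')=\phi(Q)$ meets $B$ and lies in $\phi(T)$. So $T'$ is marked.
\end{proof}

Once an element with a fixed point has been used, all later refinements at the same place remember its fixed set.

\begin{lemma}\label{lem:remember}
Suppose that one of the refinements is by an element $h$ with a fixed point, along $Y$. Let $v\in Y$ not be an endpoint of a piece at any stage. Then there is $f_v\in\Gamma$ which is $\Lambda\delta$--small on $D(v,\rho(v)/2)$, with $\Fix(f_v)=\Fix(h)$.
\end{lemma}
\begin{proof}
Immediately after the refinement by $h$, we can take $h$ itself. Suppose that $f$ works at some stage, and that the next refinement over $v$ is by $\hat h$, with new value $r>0$ at $v$. Then $f$ and $\hat h$ are $\Lambda\delta$--small on a common disc about $v$, so Lemma~\ref{lem:margulis} applies.

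If $\hat h$ has a fixed point, then $\Fix(\hat h)=\Fix(f)$, and we replace $f$ by $\hat h$. If not, then the $\hat h$--invariant set $\Fix(f)$ meets $[v,\hat h(v)]$, an interval of length $\delta r$. Hence $|d_f(v)|\le\Lambda\delta^2r$, and $f$ is still $\Lambda\delta$--small on $D(v,r/2)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Suppose first that none of $h_1,\dots,h_k$ has a fixed point. By Lemma~\ref{lem:affine}, $g$ has distortion at most $2$ on $J_k$, and $|g(J_k)|\ge\epsilon/10$. So $\theta(J_k)\ge c_1/2$. This contradicts Lemma~\ref{lem:spread} and \eqref{eq:eta}.

Otherwise, let $h_{j+1}$ be the first of these elements with a fixed point. By Lemma~\ref{lem:spread}, $\theta(J_j)\le18\eta$. Let $Y$ and $u_0$ be the interval and starting point of the refinement by $h_{j+1}$. Then $Y$ contains one of the two halves of $J_j$. This is clear if $u_0\notin J_j$, since $Y$ contains $u_0$ and $u^*$. If $u_0\in J_j$, it follows from Proposition~\ref{prop:refine}(2), Lemma~\ref{lem:slow} and $M>4C$. Let $J'$ be the middle half of this half, so that $|J'|=|J_j|/4$.

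Lemma~\ref{lem:remember} provides elements $f_v$ for $v=u^*$ and for all but finitely many $v\in J'$. They all have the same fixed set, which contains none of these points $v$. Put $p=gf_{u^*}g^{-1}$. By Lemmas~\ref{lem:conj} and~\ref{lem:affine}, $p$ is $3\Lambda\delta$--small on a disc of radius greater than $\epsilon/4$. So $p\in F$.

For each such $v\in J'$ we have $\Fix(gf_vg^{-1})=\Fix(p)$. By the choice of $c_2$,
\[ \theta\bigl(g([v,f_v(v)])\bigr)\ge c_2. \]
The interval $[v,f_v(v)]$ has length at most $\Lambda\delta\rho(v)$. So $g$ has distortion at most $2$ on it, and $\theta([v,f_v(v)])\ge c_2/2$. It also lies in $J_j$, since $\rho(v)\le4Cr_j$ by Lemma~\ref{lem:slow}. These intervals cover $J'$ up to a finite set, and the covering fact gives
\[ |J_j\setminus A|\ge\frac12\cdot\frac{c_2}2|J'|=\frac{c_2}{16}|J_j|. \]
This again contradicts \eqref{eq:eta}. So no such set $A$ exists, and $G$ is ergodic.
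\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:foliation}]
The image of $\pi_1(X)$ is finitely generated, and acts minimally because the leaves are dense. A measurable union of leaves meets a fiber in an invariant measurable set. By Theorem~\ref{thm:main} this set is null or conull, and we conclude by Fubini's theorem in foliation charts.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:dichotomy}]
A minimal set is finite, a Cantor set, or the whole circle. Deroin, Kleptsyn and Navas \cite{DKN18} proved that a minimal Cantor set of a finitely generated group of analytic circle diffeomorphisms has measure zero. In the last case Theorem~\ref{thm:main} applies.
\end{proof}

\end{document}
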